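# The Kolmogorov–Zakharov dual cascade for the damped-driven wave kinetic equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study isotropic steady states of the forced and damped kinetic equation of the three-dimensional cubic Schrödinger equation. For any continuous, compactly supported source we prove that steady states exist and that their dissipation is anomalous. As the damping vanishes, every steady state converges to the Kolmogorov–Zakharov spectra, with universal constants, throughout both inertial ranges. The spectrum is $\omega^{-7/6}$ below the forcing and $\omega^{-3/2}(\log\omega)^{-1/3}$ above it. We assume neither small forcing nor closeness to a known solution.

## 1. Introduction

Grande and Hani [GH] derived, on subkinetic time intervals, the equation
$$\partial_tn=\mathcal K(n)-2\nu_1(1+|\mathbf k|^2)^rn+2\nu_2^2b^2$$
from the stochastically forced cubic Schrödinger equation. They asked whether it has turbulent solutions that follow the Kolmogorov–Zakharov (KZ) spectra [ZLF] in an inertial range. We answer this for isotropic spectra in dimension three.

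Write $n(\mathbf k)=f(\omega)$ with $\omega=|\mathbf k|^2$. Then $\mathcal K(n)=4\pi^3\omega^{-1/2}\mathcal N[f]$, where
$$\mathcal N[f](\omega_1)=\iint\Phi\,\big[(f_1+f_2)f_3f_4-(f_3+f_4)f_1f_2\big]\,d\omega_3\,d\omega_4,$$
$\omega_2=\omega_3+\omega_4-\omega_1$ and $\Phi=(\min_i\omega_i)_+^{1/2}$. We consider
$$\mathcal N[f]+S=D\sqrt\omega\,f\qquad\text{on }(0,\infty).\tag{1.1}$$
The source $S\in C_c(0,\infty)$ is nonnegative and nonzero. It injects wave action at rate $Q=\int S$ and energy at rate $P=\int\omega S$. Our model damping is
$$D(\omega)=\alpha\omega^{-\gamma}+\varepsilon(1+\omega)^r,\qquad\alpha,\varepsilon\ge0,\tag{1.2}$$
with $\gamma\ge2$ and $r\ge0$ fixed. The case $\alpha=0$ is the equation of [GH], and $\alpha>0$ adds a large-scale sink.

A **steady state** is a nonnegative measure $f$ solving (1.1) such that $R^{1/6}f([R,2R])$ is bounded and tends to zero as $R\to\infty$. Boundedness makes the collision integrals converge. The decay excludes a second source of wave action at infinity. Every bounded solution with $\int\sqrt\omega f<\infty$ is a steady state.

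### Previous results

The dual cascade was predicted in [DNPZ]. The collision integral diverges on the power $\omega^{-3/2}$. The correction $(\log\omega)^{-1/3}$ was derived formally and tested numerically in [ZSKN].

The rigorous results on these spectra that we know of are perturbations of $\omega^{-7/6}$.

- Escobedo, Mischler and Velázquez [EMV] studied the linearization and constructed local-in-time singular solutions of the related Uehling–Uhlenbeck equation.
- Collot, Dietert and Germain [CDG] constructed forced stationary solutions near $\omega^{-7/6}$. These need a flux from infinity much larger than the source, and they behave like $\omega^{-7/6}$ at both ends. The existence of solutions with both cascade tails is their conjectured *static ideal scenario* [CDG, §1.3].
- Wang [W] proved global-in-time stability in the same perturbative regime, leaving that scenario open.

For the stochastic Schrödinger equation itself, Bedrossian [B] proved flux laws conditional on anomalous dissipation.

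### New results

**Theorem 1 (existence and anomalous dissipation).** For every continuous $D\ge0$ there is a steady state. Every steady state is a locally integrable function and satisfies
$$\int_R^{2R}f\le C_0\,Q^{1/3}R^{-1/6}\qquad(R>0),$$
where $C_0$ is an absolute constant. For the damping (1.2) with $\alpha,\varepsilon>0$, the dissipation $\Sigma=D\sqrt\omega f$ satisfies $\int\Sigma=Q$ and $\int\omega\Sigma=P$. As $\alpha,\varepsilon\downarrow0$,
$$\Sigma\rightharpoonup Q\delta_0,\qquad\omega\Sigma\rightharpoonup P\delta_\infty\qquad\text{on }[0,\infty].$$

Let $F(\omega)=\omega^{-7/6}$, and let $j=K[F](1)\approx2.95$ be its flux, with $K$ defined in (2.6).

**Theorem 2 (universality of the KZ spectra).** Fix $S,\gamma,r$. For every $\delta>0$ there is $\Lambda$ with the following property. If $0\le\alpha,\varepsilon\le1/\Lambda$, then every steady state for the damping (1.2) is continuous and satisfies
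$$\left|\frac{f(\omega)}{(Q/j)^{1/3}\,\omega^{-7/6}}-1\right|\le\delta\quad\text{if }\ \omega\le\frac1\Lambda,\quad\alpha\omega^{1/3-\gamma}\le\frac1\Lambda,\tag{1.3}$$
$$\left|\frac{f(\omega)}{\big(\frac{P}{6\pi-24\log2}\big)^{1/3}\,\omega^{-3/2}(\log\omega)^{-1/3}}-1\right|\le\delta\quad\text{if }\ \omega\ge\Lambda,\quad\frac{\varepsilon\omega^{1+r}}{(\log\omega)^{1/3}}\le\frac1\Lambda.\tag{1.4}$$

Both ranges are maximal up to constants. Beyond them, these spectra would dissipate more than is injected.

**Corollary 3 (the static scenario of [CDG]).** The equation $-\mathcal N[f]=S$ has a steady state. Every steady state has the asymptotics (1.3) as $\omega\to0$ and (1.4) as $\omega\to\infty$.

When $\alpha=0$, wave action leaves through $\omega=0$, as in [CDG]. Theorem 2 shows that this is unavoidable for small $\varepsilon$: no steady state is then bounded.

In terms of the injection rates $Q_0=8\pi^4Q$ and $P_0=8\pi^4P$ in $\mathbb R^3$, the two laws read
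$$n\approx0.0758\,Q_0^{1/3}|\mathbf k|^{-7/3},\qquad n\approx0.0662\,P_0^{1/3}|\mathbf k|^{-3}(\log|\mathbf k|)^{-1/3}.$$
(We recall the second prefactor in [ZSKN] as $0.0526$, smaller by a factor $2^{1/3}$. We have not compared the derivations.)

We do not address uniqueness, convergence in time, anisotropic spectra, or the passage from the Schrödinger equation to (1.1).

**Method.** We use the convexity structure of the collision operator found by Lu [L] and Escobedo–Velázquez [EV]. Dyadic bounds from flux identities follow an idea from coagulation theory [FLNV]. The three-wave operator in Section 5 is the one studied in [KV]. Our touching arguments are modelled on those for nonlocal elliptic equations. The main new ingredients are a coercivity inequality (Lemma 3.3) and two nonperturbative rigidity results (Lemma 5.4 and Proposition 6.1).

## 2. The collision operator

Let $X$ be the cone of nonnegative measures on $(0,\infty)$ with
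$$\|f\|:=\sup_RR^{1/6}f([R,2R])<\infty.$$
Kernels are written for $x\le y\le z$ and extended symmetrically. Throughout, $d=y-x$.

We have $\mathcal N[f]=G[f]-\nu[f]f$. The gain $G[f]$ is the image of $\Phi\,f^{\otimes3}$ under $(\omega_2,\omega_3,\omega_4)\mapsto\omega_3+\omega_4-\omega_2$. The loss rate is
$$\nu[f](\omega)=\iint\eta\,f(dx)f(dy),\qquad\eta(x,y;\omega)=\begin{cases}2\sqrt x-\sqrt{(x+y-\omega)_+},&y\le\omega,\\\sqrt{(\omega-d)_+},&y\ge\omega.\end{cases}\tag{2.1}$$
Since $\eta\ge0$, and $\eta>0$ near $x=y$, we have $\nu[f]>0$ whenever $f\ne0$.

The symmetric trilinear form of $G$ satisfies
$$3G[f,f,\psi](\omega)=\iint\sum_{z=\omega\pm d,\ x+y-\omega}\Phi(\omega,x,y,z)\,\psi(z)\,f(dx)f(dy).\tag{2.2}$$
Ordering the three frequencies gives, for functions,
$$G[f](\omega)=2\iint_{x<y}\sqrt{x\wedge\omega}\,f(x)f(y)\big[f(y+|\omega-x|)+1_{2y<\omega+x}f(\omega-d)\big]dx\,dy.\tag{2.3}$$
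Both arguments in the bracket exceed $\max(y,\omega/2)$.

**Convex comparison functions.** By (2.1) and (2.2), $3G[f,f,\psi]-\nu[f]\psi=\iint q_\psi\,f(dx)f(dy)$. With $s=x+y-\omega$,
$$q_\psi=\begin{cases}\sqrt x\,[\psi(\omega+d)+\psi(\omega-d)-2\psi(\omega)]+\sqrt{s_+}\,[\psi(\omega)+\psi(s)],&y\le\omega,\\\sqrt{(\omega-d)_+}\,[\psi(\omega-d)-\psi(\omega)]+\sqrt{x\wedge\omega}\,[\psi(\omega+d)+\psi(s)],&y\ge\omega.\end{cases}\tag{2.4}$$
In the second case $\omega-d\le x\wedge\omega$. Hence, for convex $\psi\ge0$,
$$q_\psi\ge1_{y\ge\omega}\sqrt{x\wedge\omega}\;\psi(x+y-\omega)\ge0.\tag{2.5}$$

**The flux potential.** The weak form of the operator is
$$\int\varphi\,\mathcal N[f]=\iiint\Phi\,(\varphi_3+\varphi_4-\varphi_1-\varphi_2)\,f_1f_2f_3.$$
Sum over the three choices of $\omega_3$ among $x\le y\le z$, and put $w=x+y-z$. The resulting kernel is
$$\sqrt x\,[\varphi(z+d)+\varphi(z-d)-2\varphi(z)]+\sqrt{w_+}\,[\varphi(z)+\varphi(w)-\varphi(x)-\varphi(y)].$$
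Expressing this through $\varphi''$ gives $\mathcal N[f]=K[f]''$, where
$$K[f](\omega)=\tfrac13\iiint k\,f^{\otimes3},\qquad k=\sqrt x\,(d-|z-\omega|)_++\sqrt{w_+}\,\min(\omega-w,\,z-y,\,z-\omega)_+.\tag{2.6}$$
By homogeneity $K[F]=j\omega$, so $\mathcal N[F]=0$.

**Estimates.** We have $0\le k\le2\sqrt{x\wedge\omega}\,(y\wedge\omega)\,1_{z>\omega/2}$. Dyadic summation gives
$$K[f](\omega)\lesssim\|f\|^2\omega^{7/6}f((\omega/2,\infty))\lesssim\|f\|^3\omega,\tag{2.7}$$
$$I[f](\omega):=\iint\sqrt{x\wedge y\wedge\omega}\,f(dx)f(dy)\lesssim\|f\|^2\omega^{1/6}.\tag{2.8}$$
Also $\nu[f]\le2I[f]$, $\,G[f,f,1]\le I[f]$, and $G[f]([\omega,2\omega])\lesssim I[f](\omega)\,f([\omega/2,\infty))$.

In each of these bounds, frequencies outside $[\omega/\Lambda,\Lambda\omega]$ account for a fraction $O(\Lambda^{-1/6})$. Thus, if $f_n$ is bounded in $X$ and converges vaguely to $f$, then $G[f_n]\to G[f]$ vaguely, and $\nu[f_n]\to\nu[f]$ and $K[f_n]\to K[f]$ locally uniformly. In particular $\mathcal N=K''$ holds on all of $X$. We pass to subsequences without comment.

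## 3. Proof of Theorem 1

**Lemma 3.1.** Suppose $f\in X$, $R^{1/6}f([R,2R])\to0$ at infinity, and $\Sigma:=\mathcal N[f]+S\ge0$. Then
$$K[f](\omega)=\int(\omega\wedge y)\,(S-\Sigma)(dy)\le\min(Q\omega,P),\qquad\int\Sigma\le Q,\qquad\int y\Sigma\le P.\tag{3.1}$$
Moreover, any $f\in X$ with $K[f]\le P$ satisfies
$$M(R/2)\,f([R,2R])^2\le16P/R,\qquad M(R):=\int_0^R\sqrt\omega\,f.\tag{3.2}$$

*Proof.* The function $K[f]-\int(\omega\wedge y)S$ has second derivative $\Sigma$. By (2.7) it vanishes at zero and is $o(\omega)$ at infinity. This gives the identity. The bounds on $\Sigma$ follow from $K\ge0$ by letting $\omega\to0$ and $\omega\to\infty$. For (3.2), integrate the first term of $k$ over $\omega\in(0,4R)$, keeping only $x\le R/2$ and $y,z\in[R,2R]$. ∎

The next lemma removes singular parts and concentration defects.

**Lemma 3.2.** Let $0\le b\le f$ in $X$, with $b\ne f$ and $\nu[f]b\le G[b]$. Suppose that $K[f]$ is bounded, or that $f-b\ge cF$ on a half-line $[t_0,\infty)$ for some $c>0$. Then $b=0$.

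*Proof.* We have $K[b]''\ge(\nu[f]-\nu[b])b\ge\nu[f-b]\,b$. So $K[b]$ is convex, and $0\le K[b]\le C\omega$ implies $\int\nu[f-b]\,db<\infty$.

Under the second hypothesis, $\nu[f-b]\gtrsim\omega^{1/6}$ for large $\omega$, so $b((\omega/2,\infty))=o(\omega^{-1/6})$. By (2.7), either hypothesis therefore gives $K[b]=o(\omega)$ at infinity. Convexity forces $K[b]=0$. Hence $\nu[f-b]\,b=0$, and $b=0$. ∎

**Lemma 3.3 (coercivity).** If $f\in X$ is a function, $K[f]\le Q\omega$ and $\int|\mathcal N[f]|\le2Q$, then $\|f\|\le C_0Q^{1/3}$.

*Proof.* The hypotheses and the norm are invariant under $f\mapsto R^{7/6}f(R\,\cdot)$. If the claim fails, there are functions $f_n$ with $\|f_n\|=1$, $f_n([1,2])\ge\frac12$ and $Q_n\to0$. A vague limit $f$ has $K[f]=0$. Since $k(x,y,y;y)>0$ for $x<y$, we get $f=a\delta_{\omega_0}$ with $a>0$.

Let $p_n$ be the restriction of $f_n$ to an interval that shrinks to $\omega_0$ so slowly that $f_n-p_n\to0$ in $L^1_{\rm loc}$. The difference $G[f_n]-G[p_n]$ is nonnegative and tends vaguely to zero, so it also tends to zero in $L^1_{\rm loc}$. Since $\nu[f](\omega_0)=a^2\sqrt{\omega_0}$ and $\mathcal N[f_n]\to0$ in $L^1$,
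$$\|p_n*p_n*\check p_n-a^2p_n\|_{L^1}\to0,\qquad\check p_n(x)=p_n(-x).$$
Thus $|\hat p_n|\,\big||\hat p_n|^2-a^2\big|\to0$ uniformly. But $\hat p_n(0)\to a$, and each $\hat p_n$ vanishes at infinity. So $|\hat p_n|$ takes the value $a/2$, a contradiction. ∎

*Proof of Theorem 1.* Let $f$ be as in Lemma 3.1, with nonzero absolutely continuous part. Every steady state qualifies, because $(\nu[f]+D\sqrt\omega)f\ge S$. If $b$ is the singular part of $f$, then $G[f]-G[b]$ is absolutely continuous. Hence $\nu[f]f\le G[f]+S$ implies $\nu[f]b\le G[b]$. Lemma 3.2 gives $b=0$, and Lemma 3.3 gives $\|f\|\le C_0Q^{1/3}$.

For existence, take a continuous cutoff $0\le\zeta_n\le1$ supported in $[1/n,n]$ and equal to one on $[2/n,n/2]$. Consider the map
$$f\mapsto f+\tau\omega^{-1/2}\big(\zeta_nG[f]+S-\nu[f]f\big)-\tau(D+1/n)f$$
on the weak-* compact convex set of measures $f\ge0$ on $[1/n,n]$ with $\int\sqrt\omega f\le nQ$. It is continuous. For large $n$ and small $\tau$ it preserves this set, because $\int G[f]=\int\nu[f]f$.

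The Schauder–Tychonoff theorem gives a fixed point $f_n$, to which the first paragraph applies. A vague limit $f\in X$ solves (1.1) and has $K[f]\le P$. By (3.2) it has the required decay.

If $\alpha>0$, then $\int f<\infty$ by (3.1). So $K[f]=O(\omega^{3/2})$ at zero, and $\int\Sigma=Q$. If $\varepsilon>0$, then $\int\omega^{3/2}f<\infty$. So $K[f]\to0$ at infinity, and $\int\omega\Sigma=P$.

Finally, as $\alpha,\varepsilon\to0$, the uniform bound gives $\Sigma\to0$ on compact subsets of $(0,\infty)$. Since $\Sigma([\Lambda,\infty))\le P/\Lambda$ and $\int_0^{1/\Lambda}\omega\Sigma\le Q/\Lambda$, the two limits follow. ∎

## 4. Pointwise bounds

From now on $D$ is given by (1.2), with $\alpha,\varepsilon$ small. Constants may depend on $S,\gamma,r$. Put $\omega_\alpha=\alpha^{1/(\gamma-1/3)}$.

We use the representative $f=(G[f]+S)/(\nu[f]+D\sqrt\omega)$. It is lower semicontinuous, because $G[f]$ is the increasing limit of the continuous gains of bounded, compactly supported truncations of $f$.

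**Spreading.** If $f\ge\theta$ on an interval $J\subset[1/L,L]$, then $G[f]\ge c_L\theta^3|J|^2$ on the doubled interval intersected with $[1/L,L]$. By iteration, a lower bound on one interval gives a lower bound on any compact set where $\nu+D\sqrt\omega$ is bounded. In particular $f>0$.

A **low sequence** consists of steady states $f_n$ and scales $R_n$ such that $\alpha_n$, $\varepsilon_n$, $R_n$ and $\omega_{\alpha_n}/R_n$ all tend to zero. The functions $u_n(t)=R_n^{7/6}f_n(R_nt)$ are bounded in $X$ and satisfy, locally uniformly,
$$G[u_n]=(\nu[u_n]+o(1))\,u_n,\qquad K[u_n](t)\to Qt.\tag{4.1}$$
For the second statement, put $\omega=R_nt$. By (3.1) and Theorem 1, for any fixed large $\Lambda$,
$$0\le Q-\frac{K[f_n](\omega)}\omega\le\frac{Q+P}\Lambda+\Sigma_n([\omega/\Lambda,\Lambda])\le\frac{Q+P}\Lambda+C_\Lambda\big(\alpha_n\omega^{1/3-\gamma}+\varepsilon_n\big).$$

**Lemma 4.1.** Every low sequence has $\liminf u_n(1)>0$.

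*Proof.* Suppose $u_n(1)\to0$ and $u_n\to u$ vaguely. By (2.7) and (4.1), $u((t,\Lambda_0t))\ge ct^{-1/6}$ for some $\Lambda_0$ and all $t$. For $\psi=t^{-7/12}$, (2.5) then gives
$$3G[u,u,\psi]-\nu[u]\psi\ge ct^{1/6}\psi.$$

By (2.2), the form $J_u(\phi,\phi')=3\int\phi\,G[u,u,\phi']\,dt$ is symmetric with nonnegative kernel. For $t\le t'$,
$$J_u(1_{[t,2t]},1_{[t',2t']})\lesssim t^{4/3}t'^{-1/6}.$$
This is (2.8) if $t'\le8t$. Otherwise only $y\gtrsim t'$ contributes in (2.2), which gives the same bound. With the weights $\psi$ inserted, the bound becomes $(t/t')^{3/4}$.

Put $W=[1/\Lambda,\Lambda]$ and $\phi=\psi1_W$. Summing over dyadic blocks gives $J_u(\phi,\psi-\phi)\le C$. For large $\Lambda$ we conclude that
$$J_u(\phi,\phi)-\int\nu[u]\phi^2\ge c\log\Lambda-C>0.\tag{4.2}$$

Fix a small $\delta$, and let $v_n(t)=1_W(t)\min_{|s|\le\delta}u_n(t+s)$. By spreading, $\theta_n:=\sup v_n\to0$. So $b_n=(u_n-\theta_n)_+$ converges vaguely to $u$. By (2.2), for $t\in W$ and $|s|\le\delta$,
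$$G[u_n](t+s)\ge3G[b_n,b_n,u_n\wedge\theta_n](t+s)\ge(1-\delta\Lambda)\,3G[b_n,b_n,v_n](t).$$
Choose the minimizing $s$ and use (4.1). This gives
$$(1-\delta\Lambda)\,3G[b_n,b_n,v_n]\le\big(\max_{|s|\le\delta}\nu[u](\cdot+s)+o(1)\big)v_n\quad\text{on }W.$$
Symmetry and the AM–GM inequality (Schur's test) give $J_{b_n}(\phi,\phi)\le J_{b_n}(\phi^2/v_n,v_n)$. Letting $n\to\infty$ and then $\delta\to0$ contradicts (4.2). ∎

By a diagonal argument and spreading, there is $\Lambda_1$ such that for all small $\alpha,\varepsilon$ and every $L$,
$$f\ge c_LF\quad\text{on }[\Lambda_1\omega_\alpha,L].\tag{4.3}$$
Put $\rho=\omega\wedge1$. Then
$$\nu[f]+D\sqrt\omega\ge c\rho^{1/6},\qquad I[f]\le C\rho^{1/6}.\tag{4.4}$$
For the first bound, use $D$ if $\omega\le2\Lambda_1\omega_\alpha$, and the pairs $x,y\in[\rho/2,\rho]$ otherwise. For the second, $M(1/2)\ge c$, so (3.2) gives $f([R,2R])\le CR^{-1/2}$ for $R\ge1$.

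**Lemma 4.2.** The steady state $f$ is continuous, and $f\le C\rho^{-7/6}$.

*Proof. Step 1: uniform integrability.* We claim that, for each $L$, the functions $R^{7/6}f(Rt)$ with $R\le L$ are uniformly integrable on $[1,2]$, uniformly over steady states.

Otherwise choose such functions $u_n\to u$ with $\int_1^2(u_n-n)_+\ge c$. Let $b^A$ be the vague limit of $(u_n-A)_+$ for $A\in\mathbb N$, and let $b=\lim_Ab^A$. Then $b\ne0$.

We have $G[u_n]\le G[(u_n-A)_+]+3AI[u_n]$. On each compact set, the equation and (4.4) therefore give
$$\nu[u_n](u_n-CA)_+\le G[(u_n-A)_+].$$
Hence $\nu[u]b\le G[b]$.

The ratio $\omega_{\alpha_n}/R_n$ is bounded, since (3.1) gives $\alpha_nR_n^{1/3-\gamma}u_n([1,2])\lesssim Q$. If $R_n\to0$, then (4.3) gives $u-b\ge cF$ on a half-line. If $R_n\to R>0$, then $K[u]$ is bounded, and $u\ne b$ by (4.3). In both cases Lemma 3.2 gives $b=0$, a contradiction.

*Step 2: boundedness.* Split (2.3) according to whether $f(y)\le A\rho^{-7/6}$. By (4.4), $f\le CA\rho^{-7/6}+Tf$, where
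$$T\phi(\omega)=C\rho^{-1/6}\iint_{x<y,\ f(y)>A\rho^{-7/6}}\sqrt{x\wedge\omega}\,f(x)f(y)\big[\phi(y+|\omega-x|)+1_{2y<\omega+x}\phi(\omega-d)\big].$$
The arguments of $\phi$ exceed $\omega/2$ and have slope $\pm1$ in $\omega$. Consider the two norms $\sup\rho^{7/6}|\phi|$ and $\sup_\omega\rho^{1/6}\int_\omega^{\omega+\rho}|\phi|$. For each of them,
$$\|T\|\le C\sup_\omega\rho^{-1/6}\iint_{x<y,\ f(y)>A\rho^{-7/6}/3}\sqrt{x\wedge\omega}\,f(x)f(y).$$
The region $y\notin[\rho/\Lambda,\Lambda\rho]$ contributes $O(\Lambda^{-1/6})$. By Step 1, the rest tends to zero as $A\to\infty$. Fix $A$ so that $\|T\|\le\frac12$ for both norms.

Since $f$ is finite in the second norm, iteration gives $f\le C\rho^{-7/6}$ almost everywhere. By lower semicontinuity this holds everywhere. By (2.3), the gains of the truncations $f1_{[1/n,n]}$ now converge locally uniformly, so $f$ is continuous. ∎

## 5. The direct cascade

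By (3.2), $M(2R)\le M(R)+C$ for $R\ge\frac12$. Consequently
$$M(R)\le CM(R')\big(1+\log(R/R')\big)\qquad(\tfrac12\le R'\le R).$$
For $R\ge1$, write $M=M(R)$ and define
$$\Psi(R)=R^{-3/2}M^{-1/2},\quad\vartheta(R)=D(R)RM^{-1/2},\quad u(t)=\frac{f(Rt)}{\Psi(R)},\quad\mu(dx)=M^{-3/2}\sqrt{x\wedge1}\,u(x)\,dx.$$
Then $\mu((0,t])=M(Rt)/M$ for $t\le1$, and $\mu((1,\infty))\le CM^{-3/2}$. The preceding bounds also give
$$u([t,2t])\le Ct^{-1/2}\big(1+\log_+(1/t)\big)^{1/2},\tag{5.1}$$
$$\vartheta(tR)\le C\alpha(tR)^{-1}+Ct^{1/2}\vartheta(R)\qquad(1/R\le t\le2).\tag{5.2}$$

For $R$ beyond the support of $S$, equation (1.1) at $\omega=R$ reads $\vartheta u(1)=M^{-3/2}\mathcal N[u](1)$. By (2.3), this is
$$\tfrac12\vartheta\,u(1)=\iint_{x<y}\big[u(y+|1-x|)+1_{2y<1+x}u(1-d)-\tilde\eta\,u(1)\big]u(y)\,dy\,\mu(dx).\tag{5.3}$$
Here $\tilde\eta=\eta/\sqrt{x\wedge1}\in[0,2]$ equals $2$ if $x+y\le1$ and vanishes if $d\ge1$. For $y<\frac12$ the bracket is the second difference
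$$\Delta_du:=u(1+d)+u(1-d)-2u(1).$$

A **high sequence** has $\alpha_n,\varepsilon_n\to0$, $R_n\to\infty$ and $\vartheta_n(R_n)\to0$. It remains high if $R_n$ is replaced by any $R_n'\to\infty$ with $R_n'=O(R_n)$.

**Lemma 5.1.** Along a high sequence, $M_n(R_n)\to\infty$ and $\mu_n\to\delta_0$. Every vague limit $u$ of $u_n$ has full support and satisfies
$$B[u](t):=\iint\big(y\wedge z-|y\vee z-t|\big)_+\,u(dy)u(dz)=P\qquad(t>0).$$

*Proof.* The energy dissipated in $[R',2R']$, for $R'\ge1$, is $O(\vartheta(R'))$. By (3.1) and (5.2),
$$0\le P-K[f](Rt)\le(Q+tP)/\Lambda+C_\Lambda\big(\alpha+\varepsilon+\vartheta(R)\big).$$
Hence
$$K[f_n](R_nt)=2\iiint_{x<y<z}\frac{k(x,y,z;t)}{\sqrt{x\wedge1}}\,\mu_n(dx)\,u_n(dy)\,u_n(dz)\to P.\tag{5.4}$$
The integrand is at most $C_t(y\wedge1)1_{z>t/2}$. By (5.1), $\liminf u_n((\frac12,\infty))>0$.

Suppose $M_n(R_n)$ were bounded. By the pigeonhole principle there would be $R_n'\to\infty$, with $R_n'\le R_n$, such that $M_n(\Lambda R_n')-M_n(R_n'/2)\to0$ for every $\Lambda$. For this high sequence $u_n((\frac12,\infty))\to0$, a contradiction.

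Thus $M_n(R_n)\to\infty$. It follows that $M_n(R_nt)/M_n(R_n)\to1$ locally uniformly, and $\mu_n\to\delta_0$. As $x\to0$, $k/\sqrt x\to(y-|z-t|)_+$ uniformly. So (5.1) and (5.4) give $B[u]=P$.

The identity $B[u]''=0$ says that
$$\iint[\varphi(y+z)+\varphi(|y-z|)-2\varphi(y\vee z)]\,u(dy)u(dz)=0.$$
Taking $\varphi\ge0$ supported outside $\operatorname{supp}u$ shows that the support is closed under addition. It accumulates at zero, since otherwise $u$ is finite and $B[u](t)=O(t)$. So the support is all of $(0,\infty)$. ∎

**Lemma 5.2.** There are $c,R_0,\vartheta_0>0$ such that, for small $\alpha,\varepsilon$, we have $f(R)\ge c\Psi(R)$ whenever $R\ge R_0$ and $\vartheta(R)\le\vartheta_0$.

*Proof.* Otherwise $f(R)/\Psi(R)\to0$ along a high sequence. We omit the index $n$.

Let $\theta$ be maximal with $f\ge\theta(2-\omega/R)_+$ on $[1,\infty)$. Equality holds at some $R'\in[1,2R)$, and $f(R')\le2f(R)$. By (4.3), $R'\to\infty$. Also $f(R')/\Psi(R')\to0$.

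Rescale at $R'$ instead of $R$. Then $p:=u(1)\to0$ and
$$u\ge\psi:=\bar\psi\,1_{t\ge1/R'},\qquad\bar\psi(t)=\big(pt+\sigma(1-t)\big)_+.$$
Here $\sigma\ge p$, and $\sigma\le C$ by (5.1). With $h=u-\psi$,
$$\mathcal N[u](1)\ge\iint q_\psi\,hh-p\,(\nu[u]-\nu[h])(1).$$
Since $\int\eta(x,y;1)\,dy\le C\sqrt{x\wedge1}$, the last term is $O(p\sigma M^{3/2})$.

By (2.2), $q_\psi\ge q_{\bar\psi}-2\sigma\sqrt{x\wedge R'^{-1}}\,1_{y\ge1/2}$. The correction contributes $O(\sigma M^{1/2})$, because
$$\int\sqrt{x\wedge R'^{-1}}\,u\,dx=M^{1/2}\int\sqrt{\omega\wedge1}\,f\,d\omega.$$
By (2.5), $q_{\bar\psi}\ge0$ everywhere, and $q_{\bar\psi}\ge\sigma\sqrt x/2$ for $x<\frac14$ and $1<y<\frac54$. Dividing by $\sigma M^{3/2}$ gives
$$\vartheta(R')\ge u((1,\tfrac54))-o(1).$$
This contradicts the full support in Lemma 5.1. ∎

**Lemma 5.3.** We have $f\le C\Psi$ on $[1,\infty)$.

*Proof.* For $\tau>0$, the supremum $A=\sup_{\omega\ge1}f/(\Psi+\tau)$ is finite by Lemma 4.2. We bound it independently of $\tau$.

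Choose $R'$ where the ratio exceeds $A/2$. By Lemma 4.2 we may assume that $R'$ exceeds a large constant. Then $f\le C_1f(R')$ on $[R'/8,\infty)$. Let $R$ maximize
$$f(\omega)-100C_1f(R')(\omega/R'-1)^2$$
on $[R'/2,2R']$, so that $|R/R'-1|\le\frac1{10}$. Rescale at $R$ and put $U=u(1)$. Then
$$A\le CU,\qquad u\le CU\text{ on }[\tfrac12,\infty),\qquad\Delta_du\le C_2Ud^2\text{ for }d\le\tfrac14.$$
By (5.1) and (5.3),
$$\tfrac12\vartheta U+\iint_{x<y<1/4}\big[C_2Ud^2-\Delta_du\big]u(y)\,dy\,\mu(dx)\le CU.$$
The integrand is nonnegative, so $\vartheta(R)\le C$.

For small fixed $\delta$, (5.2) and Lemma 5.2 now give $u\ge c\delta^{-3/2}$ on $[\delta,2\delta]$. Also $\mu((0,\delta))\ge c/\log(1/\delta)$. Keeping only $x<\delta<y<2\delta$, we obtain
$$\frac{c\,\delta^{-3/2}}{\log(1/\delta)}\,(2\delta U-C)\le CU.$$
A sufficiently small $\delta$ gives $U\le C$. ∎

Let $F_0=t^{-3/2}$. We compute its flux. By homogeneity $B[t^{-p}]=b(p)t^{3-2p}$, and evaluating $\frac12B''$ at $t=1$ gives
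$$\tfrac12b(p)(3-2p)(2-2p)=\int_0^\infty y^{-p}\big[(1+y)^{-p}+1_{y<1/2}(1-y)^{-p}-2\cdot1_{y<1}\big]dy.\tag{5.5}$$
For $\frac12<p<1$, and hence for $\frac12<p<3$ by analytic continuation, the right side equals
$$\frac{\Gamma(1-p)^2}{2\Gamma(2-2p)}+\frac{\Gamma(1-p)\Gamma(2p-1)}{\Gamma(p)}+\frac2{p-1}.$$
At $p=\frac32$ these three terms have derivatives $4\pi$, $\,8-16\log2$ and $-8$. Therefore
$$B[F_0]=j_0:=4\pi-16\log2.$$
Let $E_\delta$ be the integral in (5.5) for $p=\frac32$, restricted to $y>\delta$. Then $E_\delta\to0$ as $\delta\to0$.

**Lemma 5.4.** Every high sequence satisfies $u_n(1)\to(P/j_0)^{1/2}$.

*Proof.* Let $m$ and $m'$ be the infimum and supremum of the limit points of $u_n(1)$, over all high sequences. By Lemmas 5.2 and 5.3, $0<m\le m'<\infty$. Both values are attained, by a diagonal argument. Every high sequence satisfies
$$m-o(1)\le u_n/F_0\le m'+o(1)\quad\text{locally uniformly}.\tag{5.6}$$

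Take a sequence attaining $m$. The minimum points of $u_n/F_0+(t-1)^2$ on $[\frac12,2]$ tend to $1$. After rescaling at these points, we may assume $\Delta_du_n\ge-Cd^2$ for $d\le\frac14$. The region $y<\delta$ in (5.3) then contributes at least $-C\delta$.

Write the limit of $u_n$ as $mF_0+h$, where $0\le h\le CF_0$. With $\psi=mF_0$, (5.6) gives, on compact sets,
$$u_n(y)u_n(z)\ge u_n(y)\psi(z)+\psi(y)u_n(z)-\psi(y)\psi(z)-o(1).$$
Apply this to the gain terms of (5.3) with $y>\delta$. Since $\mu_n\to\delta_0$,
$$0\ge-C\delta+m^2E_\delta+m\int_\delta^\infty h(y)\big[F_0(1+y)+1_{|1-y|>\delta}F_0(|1-y|)-2\cdot1_{y<1}\big]dy.$$
The strip $|1-y|\le\delta$ contributes $O(\delta)$. Elsewhere the bracket is positive, by strict convexity of $F_0$. Letting $\delta\to0$ gives $h=0$. Lemma 5.1 then gives $m^2j_0=P$.

The limit of any high sequence is at least $mF_0$ and has the same flux as $mF_0$. So it equals $mF_0$, and by (5.6) the convergence holds in $L^1_{\rm loc}$.

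Finally, take a sequence attaining $m'$, and arrange as above that $\Delta_du_n\le Cd^2$. By Lemma 5.3 and strong convergence, (5.3) gives
$$0\le C\delta+m^2E_\delta-2m(m'-m)\int_\delta^1F_0.$$
Letting $\delta\to0$ gives $m'=m$. ∎

*Proof of (1.4).* We have $(M^{3/2})'=\frac3{2\omega}\,f/\Psi$. Along a high sequence, Lemma 5.4 applies at every scale between a large constant and $R_n$. Hence
$$M_n(R_n)^{3/2}=\big(\tfrac32m+o(1)\big)\log R_n,\qquad f_n(R_n)\sim\Big(\frac{2P}{3j_0\log R_n}\Big)^{1/3}R_n^{-3/2}.$$

Now suppose only that $R_n\to\infty$, $\alpha_n\to0$ and $\varepsilon_nR_n^{1+r}(\log R_n)^{-1/3}\to0$. Since $M\ge c$, the scales $\sqrt{R_n}$ form a high sequence. So $M_n(R_n)\gtrsim(\log R_n)^{2/3}$, and $R_n$ is itself high. This proves (1.4). ∎

## 6. The inverse cascade

The linearization at $F$ has no minimum principle, because its kernel is negative at small frequencies. The following result uses the constancy of the flux to overcome this. It is proved in Section 7.

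**Proposition 6.1 (rigidity).** Let $0\le h\le CF$. Suppose that $K[F+h](\omega)/\omega$ is constant and
$$G[F+h](1)-G[h](1)\le\nu[F+h](1).\tag{6.1}$$
Then $h=0$ almost everywhere.

*Proof of (1.3).* Lemmas 4.2 and 5.3 give $f\le CF$ on $(0,\infty)$. Let $m$ be the infimum of the limit points of $u_n(1)$ over all low sequences. It is attained, and it is positive by Lemma 4.1. Every low sequence satisfies $u_n\ge(m-o(1))F$ locally uniformly.

Take a sequence attaining $m$, and write its limit as $m(F+h)$. Let $\psi\in C_c(0,\infty)$ with $0\le\psi<mF$. For large $n$ we have $u_n\ge\psi$, so
$$G[u_n]\ge G[\psi]+3G[\psi,\psi,u_n-\psi]+3G[\psi,u_n-\psi,u_n-\psi].$$
Evaluate at $t=1$, let $n\to\infty$ using (2.2) and (4.1), and let $\psi\uparrow mF$. This gives (6.1). By Proposition 6.1, $h=0$. By (4.1), $m^3j=Q$.

The limit of any low sequence is at least $mF$ and has the same flux, so it equals $mF$. The lower bound on $u_n$ upgrades this to convergence in $L^1_{\rm loc}$. Dominated convergence in (2.3) gives $G[u_n](1)\to G[mF](1)$. By (4.1), $u_n(1)\to m$. ∎

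## 7. Proof of Proposition 6.1

Put $H(x)=\int_0^x\sqrt t\,h(t)\,dt$ and $\Theta=\sup_xx^{-1/3}H(x)$. Expanding in powers of $h$,
$$\tfrac12\big(K[F+h]-K[F]\big)=K_1+K_2+K_3=\Xi\,\omega\tag{7.1}$$
for a constant $\Xi$. The three terms are nonnegative, and have the form
$$K_1=\omega^{2/3}\int\kappa(x/\omega)\,dH(x),\qquad K_2=\iint_{x<y}k_2\,hh,\qquad K_3=\iiint_{x<y<z}k\,hhh.$$
Here $k_2(x,y;\omega)=\int k(x,y,t;\omega)F(t)\,dt$ and $\sqrt x\,\kappa(x)=\frac12\int k_2(x,t;1)F(t)\,dt$.

Write $q=q_F$, evaluated at $\omega=1$ unless stated otherwise. Hypothesis (6.1) becomes
$$\int\lambda\,dH+\mathsf q\le0,\qquad\mathsf q:=\iint_{x<y}q\,hh\ge0,\tag{7.2}$$
where, with $v=x\wedge1$,
$$\sqrt x\,\lambda(x)=\int_0^\infty F(t)\Big\{\sqrt{t\wedge v}\,\big[1_{2t<1+x}F(1+x-t)+F(|1-x|+t)\big]-\eta(x,t;1)\Big\}dt.\tag{7.3}$$
This is the linearized kernel studied in [EMV].

Polarizing $K''=\mathcal N$ gives two facts:

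- $\lambda(x)=\partial_\omega^2\big[\omega^{2/3}\kappa(x/\omega)\big]_{\omega=1}$ for $x\ne1$.
- $\partial_\omega^2k_2$ equals $q(x,y;\omega)$ minus nonnegative point masses at $\omega=x$ and $\omega=y$.

We shall prove incompatible upper and lower bounds for $\Xi$ in terms of $\Theta$. Define $\chi(x)=1$ for $x<1$ and $\chi(x)=0.385\,x^{-1/2}$ for $x>1$.

### 7.1 The linear term

**Lemma 7.1.** For $x\ne1$ the following hold.

(a) $\kappa-\frac{12}5\lambda\le(1.15-22.5x^2)_+$.

(b) $\chi-12\lambda\le\frac{10}3\Big(1-\big(\frac{(x-0.05)_+}{0.15}\big)^2\Big)_++0.385\,(x\vee125)^{-1/2}$.

(c) $\kappa\ge0.47$ on $(0,1)$, and $\int_1^\infty\kappa\,x^{-4/3}dx\ge1.139$.

*Proof. Step 1: series.* In (7.3), first replace $F$ by $t^{-p}$ with $\frac12<p<1$, and write $\sqrt{t\wedge v}=\sqrt v-(\sqrt v-\sqrt t)_+$. The first part gives two Beta integrals. Expand the second part and the $\eta$ term by the binomial theorem, and continue analytically to $p=\frac76$.

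With $(\cdot)_n$ the rising factorial, set
$$a_n=\frac{(4/3)_n}{n!},\quad g_n=\frac{(7/6)_n}{(4/3)_n},\quad c_n=12\frac{(7/6)_n}{(5/6)_n}+6g_n,\quad e_n=12\frac{(1/6)_n}{(3/2)_n},$$
$$\beta_\pm=\Big(\frac2{\sqrt3}\pm1\Big)\frac{6\,\Gamma(5/6)^2}{\Gamma(2/3)},\qquad\beta_+=12.16482\ldots,\quad\beta_-=0.87339\ldots$$
The result, with sums over even $n\ge0$, is
$$\lambda=-18x^{-1/6}+\sum_n\big[c_nx^{n-1/6}-(\beta_+a_n-e_n)x^n-\beta_-a_{n+1}x^{n+1}\big]\qquad(x<1),$$
$$\lambda=x^{-11/6}\sum_n\big[(c_n-e_{n+1})x^{1/6-n}-\beta_+a_nx^{-n}-\beta_-a_{n+1}x^{-n-1}\big]\qquad(x>1).$$
Since $c_0=18$, the terms in $x^{-1/6}$ cancel.

The series for $\kappa$ is obtained by dividing the coefficient of $x^s$ by $\Pi(s)=(s+\frac13)(s-\frac23)$. The homogeneous solutions $x^{-1/3}$ and $x^{2/3}$ do not occur. Indeed, (2.6) gives $\kappa(x)=\kappa(0+)+O(x)$ at zero, and the bound on $k$ gives $\kappa(x)=O(x^{-1/2})$ at infinity.

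*Step 2: signs.* We claim that the $n$-th bracket contributes nonnegatively to each of $\lambda$, $\kappa$ and $\frac{12}5\lambda-\kappa$. This holds for $n\ge4$ if $x<1$, and for all $n$ if $x>1$.

In these brackets the first term, $A_nx^s$, carries the largest power and the smallest $\Pi>0$. So it suffices to show that
$$A_n\Big(1-\frac5{12\,\Pi(s)}\Big)\ge\beta_+a_n+\beta_-a_{n+1}.\tag{7.4}$$
For $x>1$ and $n=0,2$, this follows from $14.4>13.4$ and $23.6>20.5$.

For $n\ge4$ we have $\Pi(s)\ge3n$, $\,e_{n+1}\le0.4g_n$ and $a_{n+1}\le a_n(1+\frac1{3n})$. The sequence $12(7/6)_n/\big((5/6)_na_n\big)$ tends to $\beta_++\beta_-$, and its consecutive ratios are $1+\frac1{18(n+5/6)(n+4/3)}$. It is therefore at least $(\beta_++\beta_-)(1-\frac1{18n})$.

It follows that the left side of (7.4) exceeds the right side by at least $5g_n-3a_n/n$. This is positive, because $ng_n/a_n$ increases with $n$ and exceeds $1$ at $n=4$.

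*Step 3: the range $x<1$.* The remaining terms have these coefficients, to within $10^{-4}$:

| | $1$ | $x$ | $x^{11/6}$ | $x^2$ | $x^3$ |
|---|---|---|---|---|---|
| $\lambda$ | $-0.1648$ | $-1.1645$ | $24.7295$ | $-18.3008$ | $-1.5096$ |
| $\kappa$ | $0.7417$ | $-2.6202$ | $9.7831$ | $-5.8824$ | $-0.1941$ |

By Step 2,
$$\kappa-\tfrac{12}5\lambda\le1.138+0.175x-49.56x^{11/6}+38.04x^2+3.43x^3,$$
$$1-12\lambda\le2.98+13.98x-296.74x^{11/6}+219.62x^2+18.12x^3.$$
On $(0,\frac14]$ use $x^{11/6}\ge2^{1/3}x^2$ and $x^3\le x^2/4$. The right sides are then at most $1.138+0.175x-23.5x^2$ and $2.98+13.98x-149x^2$. Completing the square gives (a) and (b) there.

After division by $x^{11/6}$, both right sides are convex in $\log x$. They are negative at $\frac14$ and at $1$, hence on $[\frac14,1]$.

The five-term lower bound for $\kappa$ is convex on $(0,1)$. At $\frac14$ its value exceeds $0.485$ and its slope lies in $(0,0.055)$. So $\kappa\ge0.47$.

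*Step 4: the range $x>1$.* Part (a) is Step 2. The bracket $n=0$ gives
$$12\lambda\ge200x^{-5/3}-160x^{-11/6},\qquad\kappa\ge\tfrac{75}{14}x^{-5/3}-3.244\,x^{-11/6}-0.1331\,x^{-17/6}.$$
Integrating the second bound gives (c). The function $0.385x^{7/6}+160x^{-1/6}$ is convex in $\log x$ and is below $200$ at $x=1$ and $x=125$. So $\chi\le12\lambda$ on $(1,125]$. Since $\lambda\ge0$ for $x>1$, (b) follows. ∎

### 7.2 The quadratic term

We use the bound $\Delta_dF\ge\frac52d^2$, which follows from the binomial series.

**Lemma 7.2.**

(a) $k_2(x,y;1)\le\frac{12}5\,q(x,y)$.

(b) $\frac23\int_0^1\omega^{-4/3}k_2(x,y;\omega)\,d\omega\ge0.38\sqrt{xy}$ for $x<y\le\frac12$.

*Proof of (a).* If $y\le1$, then $k_2(x,y;1)=\int_1^\infty(\omega-1)\,q(x,y;\omega)\,d\omega$. The second difference in (2.4) is at most $\omega^{-19/6}\Delta_dF$, so it contributes at most $\frac{36}{91}\sqrt x\,\Delta_dF$. With $s=x+y-1>0$, the other term contributes at most
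$$\tfrac94s^{4/3}+\tfrac4{15}s^{5/2}\le\tfrac94\sqrt s\,\big(1+F(s)\big).$$

If $y>1$, then $k_2=o(\omega)$ at zero, so $k_2(x,y;1)\le\int_0^1(1-\omega)\,q(x,y;\omega)\,d\omega$. The term of (2.4) containing $F(x+y-\omega)$ increases with $\omega$, so it contributes at most half its value at $1$. Let $q^*(\omega)$ be the rest of (2.4). There are two cases.

For $d\le\frac12$, using $\sqrt t\,F(t+d)\le t^{-2/3}$,
$$\int_0^1(1-\omega)q^*\,d\omega\le\int_0^1\Big(t^{-2/3}(1-d-t)_++\sqrt t\,F(t+d)\big[1-t-(1-d-t)_+\big]\Big)dt\le\tfrac94.$$
On the other hand,
$$q^*(1)\ge\sqrt{1-d}\,(1+\Delta_dF)\ge(1-0.6d)(1+2.5d^2)\ge\tfrac{15}{16}.$$

For $d>\frac12$, put $e=(1-d)_+$. The two terms of $q^*$ contribute at most
$$\tfrac94e^{4/3}\le\tfrac98\sqrt e\,(F(e)-1)\qquad\text{and}\qquad\tfrac12\sqrt{x\wedge1}\,F(d)\le2\sqrt{x\wedge1}\,F(1+d).$$

*Proof of (b).* By homogeneity it suffices to bound $\frac2{3\sqrt\xi}\int_0^2\omega^{-4/3}k_2(\xi,1;\omega)\,d\omega$ from below for $0<\xi<1$. Keep only the first term of $k$. Integrate over $t<\xi$ and $t>\xi$ separately, using the convexity of $F$ in the second range. This gives
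$$k_2(\xi,1;\omega)\ge\tfrac94\big(\xi-|1-\omega|\big)_+^{4/3}+\sqrt\xi\,(\omega\wedge1-\xi)_+^2\,F(\omega\vee1).$$
With Jensen's inequality for the first term, the required quantity is at least
$$\tfrac97\xi^{11/6}+\Big(\tfrac25-2\xi-2\xi^2+\tfrac{18}5\xi^{5/3}\Big)+\tfrac49(1-2^{-3/2})(1-\xi)^2.$$
This function is convex on $(0,1)$. At $\xi=0.31$ its value exceeds $0.385$ and its derivative has absolute value below $0.001$. ∎

### 7.3 The cubic term

**Lemma 7.3.** $K_3(1)\le\mathsf q\int\chi\,dH$.

*Proof.* Let $\mathsf q_1$ be the part of $\mathsf q$ in which both frequencies exceed $1$. For such a pair at distance $e<1$, convexity in $e$ gives
$$q\ge(1-e)^{-2/3}-(1-e)^{1/2}+(1+e)^{-7/6}\ge1.\tag{7.5}$$

*Triples with $1<x$.* Here $k\le\sqrt{w_+}\,(1-w)_+\le0.385\cdot1_{0<w<1}$.

For finite measures $\sigma,\sigma'$ on the line,
$$2\,(\sigma\otimes\sigma')\{|y-z|<\tfrac12\}\le\sigma^{\otimes2}\{|y-z|<1\}+\sigma'^{\otimes2}\{|y-z|<1\}.$$
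To see this, let $a(z)$ be the $\sigma$-mass within distance $\frac12$ of $z$, and let $a'(y)$ be the $\sigma'$-mass within distance $\frac12$ of $y$. Integrate $2\le a(z)/a'(y)+a'(y)/a(z)$ over $\{|y-z|<\frac12\}$, where $a(z)\le\sigma((y-1,y+1))$ and similarly for $a'$.

Apply this to $h1_{(1,\infty)}$ and a translate of it. By (7.5), for each $x$ the pairs $y,z>1$ with $0<w<1$ have $h\otimes h$-measure at most $2\mathsf q_1$. Symmetry in $x$ and $y$ gains a factor $\frac12$. So these triples contribute at most $0.385\,\mathsf q_1\int_1^\infty h$.

*Triples with $x<1<y$.* The two terms of $k$ are at most $\sqrt x\,(1-x)$ and $x^{3/2}$, and both vanish unless $z-y<1$. By (7.5), these triples contribute at most $\mathsf q_1H(1)$.

*Triples with $y<1$.* We show that $k\le\sqrt y\,q(x,z)$, so that these triples contribute at most $(\mathsf q-\mathsf q_1)H(1)$. Put $s=x+z-1$. The second term of $k$ vanishes unless $0<z-1<x$.

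- If $z>1$ and $s\le1$, then $k\le\sqrt x\,\big[(y-s)_++(z-1)1_{z-1<x}\big]\le\sqrt x\,y$, while $q(x,z)\ge\sqrt x$.
- If $z>1$ and $s>1$, then $k\le\sqrt{w_+}\,(x-w)\le0.385x^{3/2}$. Also $k=0$ unless $s<2$, in which case $q(x,z)\ge F(2)\sqrt x>0.44\sqrt x$.
- If $z<1$ and $s>0$, then $k\le\sqrt x$ and $q(x,z)\ge s^{-2/3}\ge1$.
- If $z<1$ and $s\le0$, put $e=z-x$. Then $k\le\sqrt x\,\min\big(y,\frac{3e-1}2\big)_+$. Since $\frac{3e-1}2\le(\frac52e^2)^2$, we get $k\le\sqrt{xy}\,\Delta_eF\le\sqrt y\,q(x,z)$.

Adding the three contributions proves the lemma. ∎

### 7.4 Conclusion

*Upper bound.* For nonincreasing $E\ge0$ we have $\int E\,dH\le\Theta\int E\,d(x^{1/3})$. By (7.2) and Lemmas 7.1(a) and 7.2(a),
$$K_1(1)+K_2(1)\le\int\big(\kappa-\tfrac{12}5\lambda\big)\,dH\le\tfrac67\cdot1.15\Big(\frac{1.15}{22.5}\Big)^{1/6}\Theta\le0.61\,\Theta.$$
By (7.2) and Lemma 7.1(b), with Jensen's inequality for the first term of the majorant,
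$$\int\chi\,dH+12\mathsf q\le\int(\chi-12\lambda)\,dH\le\Big(\tfrac{10}3(0.15)^{1/3}+\tfrac{3\cdot0.385}{\sqrt5}\Big)\Theta\le2.29\,\Theta.$$
Lemma 7.3 and the AM–GM inequality give $K_3(1)\le(2.29\,\Theta)^2/48$. Hence
$$\Xi\le0.61\,\Theta+0.11\,\Theta^2.\tag{7.6}$$

*Lower bound.* By (7.1), $\Xi\ge\frac23\int_0^1\omega^{-4/3}(K_1+K_2)\,d\omega$. For $x\le\frac12$, Lemma 7.1(c) gives
$$\tfrac23\int_0^1\omega^{-2/3}\kappa(x/\omega)\,d\omega=\tfrac23x^{1/3}\int_x^\infty\kappa(t)\,t^{-4/3}dt\ge0.94-0.181\,x^{1/3}\ge0.796.$$
Together with Lemma 7.2(b), this gives
$$\Xi\ge0.796\,H(\tfrac12)+0.19\,H(\tfrac12)^2.$$
This used only (7.1), which is invariant under $h\mapsto R^{7/6}h(R\,\cdot)$. So $H(\frac12)$ may be replaced by its supremum over rescalings, which is $2^{-1/3}\Theta$. Therefore
$$\Xi\ge0.63\,\Theta+0.119\,\Theta^2.\tag{7.7}$$

Inequalities (7.6) and (7.7) force $\Theta=0$. This proves Proposition 6.1 and completes the proof of Theorem 2. Corollary 3 is the case $\alpha=\varepsilon=0$ of Theorems 1 and 2. ∎

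## References

[B] J. Bedrossian, *A note on cascade flux laws for the stochastically-driven nonlinear Schrödinger equation*, arXiv:2306.03251.

[CDG] C. Collot, H. Dietert, P. Germain, *Stability and cascades for the Kolmogorov–Zakharov spectrum of wave turbulence*, arXiv:2208.00947.

[DNPZ] S. Dyachenko, A. C. Newell, A. Pushkarev, V. E. Zakharov, *Optical turbulence: weak turbulence, condensates and collapsing filaments in the nonlinear Schrödinger equation*, Physica D 57 (1992).

[EMV] M. Escobedo, S. Mischler, J. J. L. Velázquez, *On the fundamental solution of a linearized Uehling–Uhlenbeck equation*, Arch. Ration. Mech. Anal. 186 (2007); *Singular solutions for the Uehling–Uhlenbeck equation*, Proc. Roy. Soc. Edinburgh A 138 (2008).

[EV] M. Escobedo, J. J. L. Velázquez, *On the theory of weak turbulence for the nonlinear Schrödinger equation*, Mem. Amer. Math. Soc. 238 (2015).

[FLNV] M. A. Ferreira, J. Lukkarinen, A. Nota, J. J. L. Velázquez, *Stationary non-equilibrium solutions for coagulation systems*, Arch. Ration. Mech. Anal. 240 (2021).

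[GH] R. Grande, Z. Hani, *Rigorous derivation of damped-driven wave turbulence theory*, arXiv:2407.10711.

[KV] A. H. M. Kierkels, J. J. L. Velázquez, *On the transfer of energy towards infinity in the theory of weak turbulence for the nonlinear Schrödinger equation*, J. Stat. Phys. 159 (2015).

[L] X. Lu, *The Boltzmann equation for Bose–Einstein particles: condensation in finite time*, J. Stat. Phys. 150 (2013).

[W] J. Wang, *Global stability of the Kolmogorov–Zakharov spectrum for the wave kinetic equation*, arXiv:2610.34359.

[ZLF] V. E. Zakharov, V. S. L'vov, G. Falkovich, *Kolmogorov Spectra of Turbulence I*, Springer, 1992.

[ZSKN] Y. Zhu, B. Semisalov, G. Krstulovic, S. Nazarenko, *Direct and inverse cascades in turbulent Bose–Einstein condensates*, Phys. Rev. Lett. 130 (2023), arXiv:2208.09279.
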